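# Expansive algebraic actions, unitary representations, and growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miles showed that, for countable abelian groups, expansiveness of an algebraic action is decided by finite generation and unitary characters. We determine how far this extends when characters are replaced by unitary representations. The criterion holds for $G\times A$, for every countable abelian $A$, if and only if every finitely generated subgroup of $G$ has subexponential growth. The main step is an explicit construction that works in every group of exponential growth. It also shows that quasi-Hermitian discrete groups have subexponential growth, which answers a question recorded by Samei and Wiersma. Finally, we prove Miles's theorem in its original generator-by-generator form for a class containing all abelian groups and the Heisenberg group. This gives the Heisenberg case of a conjecture of Chung and Li.

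## 1. Introduction

Acting groups are countable and discrete. An *algebraic action* of $G$ is an action by automorphisms of a compact metrizable abelian group $X$. It is determined by the left $\mathbb ZG$-module $M=\widehat X$. It is *expansive* if $\bigcap_g gU=\{0\}$ for some neighbourhood $U$ of $0$, and we then also call $M$ expansive. It is *principal* if $M=\mathbb ZG/\mathbb ZGf$. We write $\mathbb T$ for the unit circle, $\ell^1(G)$ for the complex convolution algebra, and $C^*(G)$ for the full group C\*-algebra.

**Miles's theorem** [M]. *Let $G$ be abelian. Then $M$ is expansive if and only if it is finitely generated and, as $\mathfrak a$ runs through the annihilators of a set of generators, no ring homomorphism $\mathbb ZG/\mathfrak a\to\mathbb C$ maps $G$ into $\mathbb T$.*

For arbitrary $G$, define a *unitary point* of $M$ to be a nonzero $\mathbb ZG$-homomorphism from $M$ to the Hilbert space of a unitary representation of $G$. When $G$ is abelian, $\mathbb ZG/\mathfrak a$ has a unitary point exactly when it has a ring homomorphism as above (see Lemma 1). We say that **$G$ satisfies Miles's criterion** if, for every countable $\mathbb ZG$-module $M$,
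$$M\text{ is expansive}\iff M\text{ is finitely generated and has no unitary point.}$$

### Previously known results

* Deninger and Schmidt [DS] for principal actions, and Chung and Li [CL] in general, characterized expansiveness for every $G$ by invertibility over $\ell^1(G)$. Their results do not say when unitary representations detect this invertibility.
* Einsiedler and Rindler [ER] proved the unitary criterion for principal actions of nilpotent groups. The proof in [GSV, Theorem 2.3] works whenever $\ell^1(G)$ is Hermitian, meaning that all self-adjoint elements have real spectrum. Omland [O] recently showed that this holds exactly for FC-hypercentral groups. Among finitely generated groups, that method therefore stops at the virtually nilpotent ones.
* The criterion fails if $G$ contains a free subsemigroup on two generators $a,b$. Li's example [L, Appendix A] is $f=3-(1+a-a^2)b$.
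* A group is *quasi-Hermitian* if every *finitely supported* self-adjoint element of $\ell^1(G)$ has real spectrum. Subexponential growth implies this property [H, P]. Samei and Wiersma [SW] proved that it implies amenability and, following Jenkins [J], the absence of free subsemigroups. In [SW, §4] they record the open problem of whether every (quasi-)Hermitian discrete group has subexponential growth. Omland's theorem settles the Hermitian version. His construction uses infinitely supported elements and does not address the quasi-Hermitian version.

### Results

For a nonempty finite set $S\subset G$, put
$$\omega(S)=\lim_n|S^n|^{1/n}=\inf_n|S^n|^{1/n}.$$
We say that $G$ has *locally subexponential growth* if $\omega(S)=1$ for every such $S$.

**Theorem A.** *For a countable group $G$, the following are equivalent.*

1. *$G$ has locally subexponential growth.*
2. *$G\times A$ satisfies Miles's criterion for every countable abelian group $A$, including the trivial group.*
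3. *Miles's criterion holds for the principal actions of $G\times\mathbb Z$.*
4. *Every element of $\mathbb CG$ that is invertible in $C^*(G)$ is invertible in $\ell^1(G)$.*
5. *$G$ is quasi-Hermitian.*

Thus the groups of locally subexponential growth form the largest class that is closed under products with $\mathbb Z$ and satisfies Miles's criterion.

The implication (1)⇒(2) is a short combination of [CL] with an estimate going back to Hulanicki [H], and (1)⇒(4)⇔(5) was known. The main new content is that each of (2)–(5) implies (1). This follows from the next theorem, which assumes nothing about the group beyond its growth.

**Theorem B.** *Suppose that $G$ has a finitely generated subgroup of exponential growth, and let $0<\varepsilon<1$. Write $\mathbb Z=\langle t\rangle$. There are an integer $q\geq1$ and a polynomial $F(t)$ with coefficients in $q^{-1}\mathbb ZG$ such that:*

* *(a) $\|F(z)\|_{C^*(G)}<\varepsilon$ for every $z\in\mathbb T$;*
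* *(b) $1-F(z_0)$ is not invertible in $\ell^1(G)$ for some $z_0\in\mathbb T$;*
* *(c) the principal action of $G\times\mathbb Z$ defined by $f=q(1-F)$ is not expansive, although $\pi(f)$ is invertible for every unitary representation $\pi$.*

Miles's theorem also allows one to test each generator separately. This needs more than the criterion above, because expansiveness must pass to finitely generated submodules. Let $\mathbf H$ be the discrete Heisenberg group, generated by $x,y$ with central commutator.

**Theorem C.** *Suppose that a finite-index subgroup of $G$ is a quotient of $\mathbf H\times A$, with $A$ countable abelian.*

* *(i) Every finitely generated submodule of an expansive $\mathbb ZG$-module is expansive.*
* *(ii) Let $M$ be generated by finitely many elements, with annihilators $\mathfrak a_1,\dots,\mathfrak a_r$. Then $M$ is expansive if and only if there is no irreducible unitary representation $\pi$ with a vector $v\ne0$ such that $\pi(\mathfrak a_i)v=0$ for some $i$.*

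For abelian $G$, part (ii) is exactly Miles's test. Since $\mathbb Z\mathbf H$ is Noetherian, part (i) says that every algebraic quotient of an expansive algebraic $\mathbf H$-action is expansive. Chung and Li conjectured this for amenable groups with Noetherian group ring [CL, Conjecture 3.6]. It was known for $\mathbb Z^d$ by work of Schmidt (see [CL, Corollary 3.5]), and it fails for some polycyclic groups [B].

## 2. Preliminaries

We use three published results.

**(F1)** [CL, Theorem 3.1]. A module $M$ is expansive if and only if it is finitely generated and $\ell^1(G)\otimes_{\mathbb ZG}M=0$. For $M=(\mathbb ZG)^k/J$, this holds if and only if $J$ contains the rows of a $k\times k$ matrix that is invertible over $\ell^1(G)$.

**(F2)** [DS, Theorem 3.2]. The module $\mathbb ZG/\mathbb ZGf$ is expansive if and only if $f$ is invertible in $\ell^1(G)$.

**(F3)** [SW, Theorem 1.4]. A group $G$ is quasi-Hermitian if and only if each element of $\mathbb CG$ has the same spectrum in $\ell^1(G)$ as in the reduced C\*-algebra $C_r^*(G)$.

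The first two are stated in the sources for real $\ell^1$. Taking real and imaginary parts gives the complex versions.

We shall also use the following observation. If $\Lambda\to\Lambda'$ is a homomorphism of unital rings and $M=\Lambda^k/J$, then $\Lambda'\otimes_\Lambda M=\Lambda'^k/\Lambda'J$. Hence
$$\Lambda'\otimes_\Lambda M=0\iff\text{some finite matrix with rows in $J$ is left invertible over }\Lambda'. \tag{2.1}$$

**Lemma 1.** *Let $\Lambda\to\mathcal A$ be a unital ring homomorphism into a C\*-algebra, and let $M$ be a finitely generated $\Lambda$-module. Then $\mathcal A\otimes_\Lambda M\neq0$ if and only if $M$ has a nonzero homomorphism to the Hilbert space of a unital \*-representation of $\mathcal A$. The representation can be chosen irreducible.*

*Proof.* For such a Hilbert space $\mathcal H$ we have
$$\operatorname{Hom}_\Lambda(M,\mathcal H)=\operatorname{Hom}_{\mathcal A}(\mathcal A\otimes_\Lambda M,\mathcal H).$$
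This proves "if". Conversely, a nonzero finitely generated $\mathcal A$-module has a simple quotient. Every simple module over a C\*-algebra is isomorphic to the Hilbert space of an irreducible \*-representation [D, §2.9]. ∎

In particular, a finitely generated $\mathbb ZG$-module $M$ has no unitary point if and only if $C^*(G)\otimes_{\mathbb ZG}M=0$. Since $\mathbb ZG\subset\ell^1(G)\subset C^*(G)$, (F1) shows that the implication "⇒" in Miles's criterion holds for every group.

For $g\in G$, the coefficient functional $a\mapsto a_g$ extends to $C^*(G)$ as $a_g=\langle\lambda(a)\delta_e,\delta_g\rangle$, where $\lambda$ is the regular representation. It satisfies
$$\Big(\sum_g|a_g|^2\Big)^{1/2}\le\|a\|_{C^*(G)}. \tag{2.2}$$

## 3. Subexponential growth

**Proposition 2.** *Let $G$ have locally subexponential growth. Every finite matrix over $\mathbb CG$ that is left invertible over $C^*(G)$ is left invertible over $\ell^1(G)$. Consequently $G$ satisfies Miles's criterion.*

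*Proof.* Suppose $YB=1$, with $B$ over $\mathbb CG$ and $Y$ over $C^*(G)$. Then $1=B^*Y^*YB\le\|Y\|^2B^*B$. So, for small $c>0$, the matrix $D=1-cB^*B$ has C\*-norm $\rho<1$.

Let $S$ be a nonempty finite set supporting all entries of $D$. The entries of $D^n$ are supported in $S^n$. By (2.2) and Cauchy–Schwarz, each has $\ell^1$-norm at most $|S^n|^{1/2}\rho^n$. Since $\omega(S)=1$, the series $\sum_nD^n$ converges over $\ell^1(G)$. Thus $B^*B$ is invertible over $\ell^1(G)$, and $(B^*B)^{-1}B^*$ is a left inverse of $B$.

Now let $M$ be finitely generated with no unitary point. Then $C^*(G)\otimes M=0$ by Lemma 1. By (2.1) and the first assertion, $\ell^1(G)\otimes M=0$. So $M$ is expansive by (F1). ∎

## 4. Exponential growth: proof of Theorem B

We need an element with enough cancellation to have small C\*-norm, but whose Neumann series has too little cancellation to be summable. In Li's example, a free subsemigroup prevents distinct words from cancelling. In a general group we have no control over which words coincide.

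Instead, we arrange that at every group element, all contributions of lowest order in $t$ are positive. The cancellation comes from the higher-order terms.

### Step 1. A small matrix

Put
$$W(t)=(4-t)\begin{pmatrix}1&1\\1&t\end{pmatrix}.$$
The lowest nonzero coefficient of each entry is $4$, and the $2\times2$ matrix with all entries $4$ has norm $8$. We claim that nevertheless
$$\|W(z)\|\le w:=\sqrt{2025/32}<8\qquad(z\in\mathbb T). \tag{4.1}$$

Let $c=|1+z|$. Then $|4-z|^2=25-4c^2$. The squared singular values of $\left(\begin{smallmatrix}1&1\\1&z\end{smallmatrix}\right)$ are $2\pm c$. Since $c^3-3c+2=(c-1)^2(c+2)\geq0$,
$$\|W(z)\|^2=50+25c-8c^2-4c^3\le58+13c-8c^2\le58+\frac{169}{32}=\frac{2025}{32}.$$
This proves (4.1).

Index the rows and columns of the tensor power $W^{\otimes k}$ by $I=\{0,1\}^k$. Its entries are
$$W^{\otimes k}(t)_{ij}=(4-t)^k\,t^{i\cdot j},$$
where $i\cdot j\in\{0,\dots,k\}$ is the ordinary dot product. Its norm on $\mathbb T$ is at most $w^k$.

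### Step 2. Definition of $F$

Choose a finite set $T\subset G$ with $\omega(T)>1$. For $r\geq1$, put
$$S=T^r,\qquad k=\lceil\log_2|S|\rceil,\qquad q=\lfloor(2w)^k/\varepsilon\rfloor+1.$$
We have $\omega(S)=\omega(T)^r$, and $k/r\to\log_2\omega(T)>0$ as $r\to\infty$. Hence
$$\big(4^k\omega(S)^2\big)^{1/k}\to16,\qquad q^{1/k}\to2w<16.$$
Fix $r$ so large that $q<4^k\omega(S)^2$, and put $\theta=4^k/q$. Then $0<\theta<1$ and $\theta\,\omega(S)^2>1$. Choose an integer $L\geq1$ so large that
$$\kappa:=\theta^{1+k/L}\,\omega(S)^2>1. \tag{4.2}$$

Since $|S|\le2^k$, we can list all the elements of $S$ as $(s_i)_{i\in I}$, allowing repetitions. Define
$$F(t)=\frac{t^L(4-t)^k}{q}\sum_{i,j\in I}t^{i\cdot j}s_is_j
=\theta\,t^L\Big(1-\frac t4\Big)^k\sum_{i,j\in I}t^{i\cdot j}s_is_j. \tag{4.3}$$
Its coefficients lie in $q^{-1}\mathbb ZG$.

### Step 3. The C\*-norm

Let $\mathbf r$ be the row and $\mathbf c$ the column with entries $s_i$. As the $s_i$ are unitary, $\mathbf r\mathbf r^*=\mathbf c^*\mathbf c=2^k$. So both have norm $2^{k/2}$ over $C^*(G)$. Since
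$$F(z)=q^{-1}z^L\,\mathbf r\,W^{\otimes k}(z)\,\mathbf c,$$
we get
$$\|F(z)\|_{C^*(G)}\le(2w)^k/q<\varepsilon\qquad(z\in\mathbb T).$$
This proves (a).

By the maximum principle, the same bound holds for $|z|\le1$. Therefore
$$u(z)=(1-F(z))^{-1}=\sum_{m\ge0}F(z)^m$$
converges in $C^*(G)$, uniformly on the closed disc. Each coefficient $u_g(z)$ is continuous on the closed disc and holomorphic in its interior.

### Step 4. A lower bound for the coefficients of the inverse

A *path* of length $m(\gamma)=m\geq0$ is a sequence $\gamma=((i_1,j_1),\dots,(i_m,j_m))$ in $I\times I$. Its *endpoint* is $s_{i_1}s_{j_1}\cdots s_{i_m}s_{j_m}\in G$. Its *cost* is
$$v(\gamma)=Lm+\sum_{a=1}^m i_a\cdot j_a.$$
Thus
$$Lm(\gamma)\le v(\gamma)\le(L+k)m(\gamma). \tag{4.4}$$
Expanding the powers of (4.3) shows that the Taylor series of $u_g$ is
$$\sum_{\gamma\text{ ending at }g}\theta^{m(\gamma)}\,t^{v(\gamma)}\Big(1-\frac t4\Big)^{km(\gamma)}. \tag{4.5}$$
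By (4.4), only finitely many paths contribute to each power of $t$.

Let $g\in S^{2n}$, and let $v_g$ be the least cost of a path ending at $g$. Some path of length $n$ ends at $g$, so $v_g\le(L+k)n$. By (4.4), every path of cost $v_g$ has length at most $(1+k/L)n$.

Consider the coefficient of $t^{v_g}$ in (4.5). Paths of larger cost contribute nothing, and no path in the sum has smaller cost. The coefficient is therefore
$$\sum_{\substack{\gamma\text{ ending at }g\\ v(\gamma)=v_g}}\theta^{m(\gamma)}\ \ge\ \theta^{(1+k/L)n},$$
because the sum is nonempty and $0<\theta<1$.

Let $\mu$ be normalized Lebesgue measure on $\mathbb T$. Cauchy's formula gives
$$\int_{\mathbb T}|u_g(z)|\,d\mu(z)\ge\theta^{(1+k/L)n}\qquad(g\in S^{2n}).$$
Sum over $g\in S^{2n}$ and use $|S^{2n}|\ge\omega(S)^{2n}$. This yields
$$\int_{\mathbb T}\sum_{g\in G}|u_g(z)|\,d\mu(z)\ge\kappa^n\qquad\text{for every }n. \tag{4.6}$$
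By (4.2), the integral is infinite.

### Step 5. Conclusion

Suppose that $1-F(z)$ were invertible in $\ell^1(G)$ for every $z\in\mathbb T$. Its inverse would be $u(z)$, by uniqueness of inverses in $C^*(G)$. Inversion is continuous in a Banach algebra, so $\|u(z)\|_1$ would be bounded on $\mathbb T$. This contradicts (4.6) and proves (b).

In an irreducible unitary representation of $G\times\mathbb Z$, the central element $t$ acts as a scalar in $\mathbb T$. So (a) gives $\|F\|_{C^*(G\times\mathbb Z)}\le\varepsilon<1$. Hence $f=q(1-F)$ is invertible in every unitary representation.

On the other hand, substituting $t=z_0$ defines a unital homomorphism $\ell^1(G\times\mathbb Z)\to\ell^1(G)$. By (b), it sends $f$ to a non-invertible element. So $f$ is not invertible in $\ell^1(G\times\mathbb Z)$, and (F2) gives (c). ∎

## 5. Proof of Theorem A

**(1)⇒(2).** The group $G\times A$ also has locally subexponential growth, so Proposition 2 applies.

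**(2)⇒(3).** This is a special case.

**(3)⇒(1).** If (1) fails, take $f$ from Theorem B. A unitary point of the principal module would give a vector $v\ne0$ with $\pi(f)v=0$. By Theorem B(c) there is none, yet the module is not expansive.

**(1)⇒(4).** Proposition 2 gives a left inverse in $\ell^1(G)$. It must equal the inverse in $C^*(G)$.

**(4)⇒(1).** If (1) fails, the element $1-F(z_0)\in\mathbb CG$ of Theorem B violates (4).

**(4)⇒(5).** By (4), each element of $\mathbb CG$ has the same spectrum in $\ell^1(G)$ and $C^*(G)$. The latter spectrum is real for self-adjoint elements.

**(5)⇒(4).** An element invertible in $C^*(G)$ is invertible in $C_r^*(G)$. Now apply (F3). ∎

**Example.** Let $\Gamma$ be the first Grigorchuk group, an infinite finitely generated torsion group of intermediate growth. Both $\Gamma$ and $\Gamma\times\mathbb Z$ satisfy Miles's criterion, although neither is Hermitian by [O].

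The wreath product $(\mathbb Z/2)\wr\Gamma$ is an amenable torsion group of exponential growth. Hence $((\mathbb Z/2)\wr\Gamma)\times\mathbb Z$ fails the criterion and is not quasi-Hermitian. This group is amenable. It has no free subsemigroup on two generators, since every element has a central power. So neither Li's example nor the theorem of Samei and Wiersma applies to it.

## 6. Testing generators separately: proof of Theorem C

**Part (ii) follows from part (i).** If $M$ is expansive, then so is each cyclic submodule $\mathbb ZG/\mathfrak a_i$. Hence none of them has a unitary point.

Conversely, suppose the condition in (ii) holds. By Lemma 1, no $\mathbb ZG/\mathfrak a_i$ has a unitary point. A unitary point of $M$ would be nonzero on some generator, so $M$ has none. The group $G$ has locally polynomial growth, so Proposition 2 shows that $M$ is expansive.

It remains to prove (i).

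### Step 1. Reduction to a finitely generated group

Expansiveness and finite generation are unchanged by restriction to a finite-index subgroup, and by pulling back along a surjection of acting groups. So we may assume $G=\mathbf H\times A$.

Let $M=(\mathbb ZG)^k/J$ be expansive, and let $N\subset M$ be generated by the images of rows $b_1,\dots,b_r$. By Proposition 2, it suffices to show that $N$ has no unitary point.

By (F1), $J$ contains the rows of a square matrix $B$ that is invertible over $\ell^1(G)$. The entries of $B$ and of the $b_i$ are supported in a subgroup $G_0=\mathbf H\times A_0$ with $A_0$ finitely generated. Restricting the entries of $B^{-1}$ to $G_0$ gives an inverse over $\ell^1(G_0)$. So
$$M_0=(\mathbb ZG_0)^k/(\mathbb ZG_0)^kB$$
is expansive. Let $N_0\subset M_0$ be generated by the images of the $b_i$. The image of the natural map $N_0\to N$ generates $N$, so a unitary point of $N$ would give one of $N_0$.

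We may therefore assume that $A$ is finitely generated. Then $G$ is polycyclic, so $R=\mathbb CG$ is Noetherian.

Call a finitely generated $R$-module *null* if it has no nonzero $R$-linear map to a unitary representation. Quotients and finite direct sums of null modules are null. Tensoring with $\mathbb C$ over $\mathbb Z$ preserves inclusions, and unitary points of $M$ correspond to $R$-linear ones of $\mathbb C\otimes M$. So it suffices to prove:

> Every submodule of a null $R$-module is null.

Suppose instead that $N\subset M$, with $M$ null and $N$ not null.

### Step 2. Reduction to one central character

By Lemma 1, there is a nonzero map $\varphi:N\to\mathcal H$ to an irreducible unitary representation. The centre $Z$ of $G$ acts on $\mathcal H$ by a unitary character $\chi$. Let $\mathfrak m$ be the kernel of $\chi:\mathbb CZ\to\mathbb C$. Then $\varphi(\mathfrak mN)=0$.

The ideal $\mathfrak mR$ is generated by finitely many central elements. Its Rees ring is thus a quotient of a polynomial ring over $R$, and is Noetherian. So the Artin–Rees lemma applies and gives $N\cap\mathfrak m^nM\subset\mathfrak mN$ for some $n$.

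Put $N_j=N\cap\mathfrak m^jM$, and choose $j$ with $\varphi(N_j)\ne0$ and $\varphi(N_{j+1})=0$. Then $N_j/N_{j+1}$ is a non-null submodule of $\mathfrak m^jM/\mathfrak m^{j+1}M$. The latter is null, because it is a quotient of a finite direct sum of copies of $M$.

We may therefore assume $\mathfrak mM=0$. Then $M$ and $N$ are modules over
$$Q=R/\mathfrak mR\cong\mathbb C\langle x^{\pm1},y^{\pm1}\rangle/(yx-\zeta xy)$$
for some $\zeta\in\mathbb T$.

Let $\mathcal A\supset Q$ be the rotation algebra, that is, the universal C\*-algebra generated by unitaries $x,y$ with $yx=\zeta xy$. The \*-representations of $\mathcal A$ are the unitary representations of $G$ in which $Z$ acts by $\chi$. Any $R$-linear map from a $Q$-module to a unitary representation of $G$ takes values in the $\chi$-eigenspace. So, by Lemma 1,
$$\text{a finitely generated $Q$-module $K$ is null}\iff\mathcal A\otimes_QK=0. \tag{6.1}$$

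### Step 3. The case where $\zeta$ has finite order $d$

Here $Q$ is a finitely generated module over its central subring $C=\mathbb C[x^{\pm d},y^{\pm d}]$. Choose a nonzero map from $N$ to an irreducible representation of $\mathcal A$. In that representation $x^d$ and $y^d$ act as scalars in $\mathbb T$. These scalars define a maximal ideal $\mathfrak n\subset C$ with $N/\mathfrak nN\ne0$.

Thus $N_{\mathfrak n}\neq0$, and so $M_{\mathfrak n}\neq0$. By Nakayama's lemma, the finite-dimensional space $V=M/\mathfrak nM$ is nonzero.

After multiplication by scalars in $\mathbb T$, the operators $x,y$ on $V$ satisfy $x^d=y^d=1$ and $yx=\zeta xy$. They then generate a finite group, which preserves some inner product. This inner product is $G$-invariant. The quotient map $M\to V$ now contradicts the assumption that $M$ is null.

### Step 4. The case where $\zeta$ has infinite order

We use the following standard facts.

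* The ring $Q$ is a Noetherian domain of global dimension one [MP]. Hence submodules of $Q^k$ are finitely generated and projective.
* Finitely generated projective $Q$-modules are stably free. This holds for every iterated skew Laurent extension of a field [MR, Chapter 12].
* The algebra $\mathcal A$ has a faithful tracial state, so it is stably finite: every surjective endomorphism of a module $\mathcal A^b$ is injective.

Write $M=Q^k/J$. By (6.1) and (2.1), some matrix $B$ with rows in $J$ is left invertible over $\mathcal A$. Since $Q$ is closed under the involution, $E=B^*B$ is a $k\times k$ matrix over $Q$ with rows in $J$. As in Proposition 2, it is invertible over $\mathcal A$.

Let $P\subset Q^k$ be the preimage of $N$. The composite
$$Q^k\xrightarrow{\ v\mapsto vE\ }P\hookrightarrow Q^k$$
becomes an isomorphism after tensoring with $\mathcal A$. So its first map becomes split injective, and
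$$\mathcal A\otimes_QP\cong\mathcal A^k\oplus K,\qquad\text{where }K=\mathcal A\otimes_Q(P/Q^kE).$$

By the first two facts, $P\oplus Q^a\cong Q^b$ for some $a,b$. Since $P\subset Q^k$, comparing ranks over the Ore division ring of $Q$ gives $b\le k+a$. Tensoring with $\mathcal A$ gives
$$\mathcal A^b\cong\mathcal A^{k+a}\oplus K.$$
Projection onto $b$ coordinates of the first summand is a surjective endomorphism of $\mathcal A^b$ that kills $K$. Stable finiteness forces $K=0$.

Finally, $N$ is a quotient of $P/Q^kE$, so $\mathcal A\otimes_QN=0$. By (6.1), $N$ is null. This contradiction completes the proof. ∎

## 7. What is not proved

Conditions (4) and (5) of Theorem A concern $G$ itself. The integral counterexample, however, is an action of $G\times\mathbb Z$, and the proof gives no arithmetic control over $z_0$. We do not prove that the factor $\mathbb Z$ can always be omitted from (3). We also leave open whether Theorem C holds for all nilpotent groups.
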